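\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Two Dimensional NLS Equation With Random Non-Radial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation with harmonic potential on $\R^2$, with a Wick ordered nonlinearity of any odd degree and with no symmetry assumption. We construct its Gibbs measure, which is singular with respect to the Gaussian measure, and we prove almost sure global well-posedness and invariance. For radial data we obtain almost sure global well-posedness and invariance for every real energy-subcritical power, in every dimension $d\geq2$.
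\end{abstract}

\maketitle

\section{Introduction}

Building on the one-dimensional work of Burq-Thomann-Tzvetkov \cite{BTT13}, Deng \cite{De12} proved almost sure global well-posedness and invariance of the Gibbs measure for the nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
\ii\partial_tu+(\Delta-|x|^2)u=|u|^{p-1}u
\end{equation}
on $\R\times\R^2$. His theorem has two hypotheses: the data are radial, and $p$ is an odd integer. (He also treats the focusing equation for $p<3$, which we do not consider.)

Our main result removes the radial hypothesis. Without symmetry the Gaussian field is not a function, and the nonlinearity has to be Wick ordered. For every odd $p\geq3$ we construct the Gibbs measure of the Wick ordered equation. We show that almost every initial datum gives a unique global strong solution, and that the flow preserves the measure.

We also remove the hypothesis on $p$ for radial data, as was anticipated in \cite{De12}. No renormalization is needed there, and the proof covers every dimension and every $p$ for which the potential energy is almost surely finite.

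\subsection{Gibbs measures and the harmonic potential}
The use of Gibbs measures to globalize rough solutions is due to Bourgain \cite{Bo94}. On $\mathbb{T}^2$ it was carried out in \cite{Bo96} for the cubic equation, and by Deng-Nahmod-Yue \cite{DNY24} for all odd powers. For radial data on the disc see Forlano-Wang \cite{FW}.

With a confining potential, the results on invariant measures for NLS that we know are one-dimensional \cite{BTT13,DR} or radial. Latocca \cite{La} studied radial data in all dimensions for the lens transform of the equation without potential, with $p\leq1+\frac4d$. The range of the radial focusing measures was determined in \cite{RSTW}. Non-radial random data were treated in \cite{PRT,BPT}, at regularities above that of the Gibbs measure. Closest to our setting is the work of de Bouard-Debussche-Fukuizumi \cite{DDF}, from which we take the $x$-dependent Wick ordering. For the cubic equation with added dissipation and white noise, they prove the existence of an invariant measure and of stationary martingale solutions. See \cite{DFT} for a parabolic model in three dimensions. These two works do not address the Hamiltonian flow.

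Three difficulties arise without symmetry. First, the field does not decay at infinity, and as a result the Gibbs measure is singular with respect to the Gaussian. We construct it by the variational method of Barashkov-Gubinelli \cite{BG20,BG21}, with the time parametrization of \cite{OOT}. The first invariance theorem for a singular Gibbs measure is due to Bringmann \cite{Br}.

Second, the regularity we obtain for the first Picard iterate is just below $L^2$. We therefore expand to second order, as in \cite{BOP}. The remainder gains almost half a derivative from local smoothing, which was used for random data in \cite{BPT}. This is still supercritical for $p\geq5$, so we also propagate an $L^\infty$ bound with an arbitrarily small loss.

Third, we have no smoothing for the linearized equation, whose potential has size $(\log N)^C$ at frequency $N$. Using local conservation of mass and Gaussian concentration, we show that a free wave only feels a potential of size $(\log N)^{1/4}$. This is small enough to sum the Neumann series in a scale of spaces, in the manner of Ovsyannikov.

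\subsection{Notations and preliminaries}
Except in Theorem \ref{main2} and Section \ref{rad}, the dimension is two and $p=2m+1\geq3$. Let $H=-\Delta+|x|^2$, with a real orthonormal eigenbasis $He_k=\lambda_k^2e_k$. The eigenvalues are $2n+2$, $n\geq 0$, with multiplicity $n+1$. We write
\[
\|g\|_{\HH^s}=\|H^{s/2}g\|_{2},\qquad U(t)=e^{-\ii tH},\qquad \I F(t)=-\ii\int_0^tU(t-s)F(s)\dd s,
\]
and $g^\pm$ stands for either $g$ or $\bar g$. Fix a smooth $0\leq\eta\leq1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The letters $L,M,N$ denote dyadic numbers, normally $\geq2$, and
\[
S_N=\eta(H/N^2),\qquad P_N=S_N-S_{N/2},\qquad S_1=0,\qquad S_\infty=\mathrm{Id}.
\]
Note that $S_{2N}S_N=S_N$. For $0<\gamma<1$ we use the Besov norm
\[
\|g\|_{B^\gamma_q}=\|g\|_q+\sup_{0<|y|\leq1}|y|^{-\gamma}\|g(\cdot+y)-g\|_q .
\]

Spacetime functions $w$ in the spaces below are assumed to have each $P_Nw$ continuous in time. On a given time interval define
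\begin{gather*}
\|w\|_V=\|w\|_{L^\infty_tL^2_x}+\sup_{t_0<t_1<\cdots}\Big(\sum_j\|U(-t_{j+1})w(t_{j+1})-U(-t_j)w(t_j)\|_2^2\Big)^{1/2},\\
\|w\|_*=\sup_{t'\in\R}\|U(t')w\|_{L^\infty_{t,x}},\qquad \|w\|_{V^s}=\sup_NN^s\|P_Nw\|_V,\\
\|w\|_{X_\alpha}=\|w\|_{V^{1/2-\alpha}}+\sup_NN^{-2\alpha}\|P_Nw\|_* .
\end{gather*}
Let $X$ be the set of functions that belong to $X_\alpha$ on $[-T,T]$ for all $\alpha,T>0$. Then $X\subset\mathcal{C}(\R,\HH^s)$ for all $s<\frac12$.

\subsection{Statement of results, and plan of the paper}
Let $g_k$ be independent normalized complex Gaussians, and let $\mu$ be the law of
\begin{equation}\label{random}
f=\sum_k\lambda_k^{-1}g_ke_k .
\end{equation}
Almost surely $f\in\HH^{-1-\delta}$ for all $\delta>0$. We regard $\mu$ as a measure on $\HH^{-2}$. With $\sigma_M(x)=\E|S_Mf(x)|^2$, the Wick powers $W^{j,l}_M$, of degree $j+l$, are defined by
\[
\exp\big(\xi S_Mu+\xi'\overline{S_Mu}-\xi\xi'\sigma_M\big)=\sum_{j,l\geq0}\frac{\xi^j\xi'^l}{j!\,l!}W^{j,l}_M(u).
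\]
In particular
\begin{equation}\label{shift}
W_M^{j,l}(z+v)=\sum_{j',l'}\binom j{j'}\binom l{l'}W_M^{j-j',l-l'}(z)(S_Mv)^{j'}(\overline{S_Mv})^{l'}.
\end{equation}
Put $F_M=W_M^{m+1,m}$ and $\VV_M=\frac1{m+1}\int W_M^{m+1,m+1}\dd x$. The truncated equation
\begin{equation}\label{trc}
\ii\partial_tu=Hu+S_MF_M(u)
\end{equation}
is a Hamiltonian ODE with conserved mass on finitely many modes, and is linear on the others. For each $M$ the function $\VV_M$ is bounded below. By Liouville's theorem, the global flow $\Phi_M^t$ of \eqref{trc} preserves the probability measure
\[
\mathrm{d}\nu_M=\mathcal{Z}_M^{-1}e^{-\VV_M}\dd\mu .
\]
We define $F(u)=\lim_MF_M(u)$ whenever the limit exists in $L^\infty_{\mathrm{loc}}(\R,\HH^{-2})$. The Wick ordered form of \eqref{nls} is then
\begin{equation}\label{wnls}
u=U(t)u_0+\I F(u).
\end{equation}

\begin{theorem}\label{main}
Let $p\geq3$ be an odd integer.

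(1) The measures $\nu_M$ converge weakly on $\HH^{-2}$ to a probability measure $\nu$, which is singular with respect to $\mu$.

(2) For $\nu$-almost every $u_0$, the limit $F(U(\cdot)u_0)$ exists, and \eqref{wnls} has a unique global solution $u(t)=\Phi^tu_0$ in the affine space
\begin{equation}\label{affine}
U(t)u_0+\I F(U(\cdot)u_0)+X .
\end{equation}
Moreover $\Phi_M^tu_0\to\Phi^tu_0$ in $\HH^{-1-\delta}$ for every $\delta>0$, locally uniformly in $t$.

(3) For all $s,t\in\R$, the map $\Phi^t$ preserves $\nu$, and $\Phi^{t+s}=\Phi^t\Phi^s$ $\nu$-almost everywhere.
\end{theorem}

For the second result, let $\mu_{\mathrm{rad}}$ be the law of \eqref{random} when the $e_k$ run over the radial eigenfunctions of $H$ on $\R^d$.

\begin{theorem}\label{main2}
Let $d\geq2$ and let $p>1$ be real, with $p<\frac{d+2}{d-2}$ if $d\geq3$. For $\mu_{\mathrm{rad}}$-almost every initial datum, \eqref{nls} has a global solution, unique in $\mathcal{C}(\R,L^{p+1}(\R^d))$. The flow preserves the measure $\exp(-\frac2{p+1}\|u\|_{p+1}^{p+1})\dd\mu_{\mathrm{rad}}$. The range is optimal, in the sense that $\mu_{\mathrm{rad}}(L^{p+1})=0$ if $d\geq3$ and $p\geq\frac{d+2}{d-2}$.
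\end{theorem}

Section \ref{fct} collects linear estimates. Section \ref{gib} constructs the Gibbs measure. Section \ref{multi} contains the stochastic multilinear estimates, from which Section \ref{lwp} derives the local theory. Section \ref{gwp} completes the proof of Theorem \ref{main}, and Section \ref{rad} proves Theorem \ref{main2}.

\section{Functional calculus and linear estimates}\label{fct}

Spacetime norms are taken on $[0,T]$ unless stated otherwise, and constants may depend on $T$, $p$ and the fixed exponents. Put $\omega_N(t)=(N^{-2}+|\sin2t|)^{-1}$.

\begin{lemma}\label{kernel}
For $\psi\in C_c^\infty(\R)$ and all $j,n\geq0$, we have the kernel bounds
\begin{align}
|(\psi(H/N^2)U(t))(x,y)|&\lesssim\omega_N(t),\label{k1}\\
|\nabla^j_{x,y}\psi(H/N^2)(x,y)|&\lesssim N^{2+j}\jb{N(x-y)}^{-n}\jb{x/N}^{-n}.\label{k2}
\end{align}
\end{lemma}
\begin{proof}
Write $\psi(\lambda)=\int\chi(\xi)e^{-(1+\ii\xi)\lambda}\dd\xi$ with $\chi$ Schwartz. It suffices to prove the bounds, up to powers of $\jb\xi$, for Mehler's kernel
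\[
e^{-\zeta H}(x,y)=\frac1{2\pi\sinh2\zeta}\exp\Big(-\frac{\tanh\zeta}4|x+y|^2-\frac{\coth\zeta}4|x-y|^2\Big)
\]
with $\zeta=(1+\ii\xi)N^{-2}+\ii t$. The exponential has modulus at most $1$, and $|\sinh2\zeta|^{-1}\lesssim\jb\xi\omega_N(t)$. This gives \eqref{k1}. For $t=0$ we have $\re\tanh\zeta\gtrsim N^{-2}$ and $\re\coth\zeta\gtrsim N^2\jb\xi^{-2}$, which gives the decay in \eqref{k2}. Each derivative costs
\[
\frac{|\tanh\zeta|}{(\re\tanh\zeta)^{1/2}}+\frac{|\coth\zeta|}{(\re\coth\zeta)^{1/2}}=(\re\coth\zeta)^{-1/2}+(\re\tanh\zeta)^{-1/2}\lesssim N\jb\xi.\qedhere
\]
\end{proof}

By Young's and H\"older's inequalities, for $1\leq q,r\leq\infty$ and $\theta\geq0$,
\begin{equation}\label{bern}
\|\psi(H/N^2)\|_{L^q\to L^r}\lesssim N^{2|\frac1q-\frac1r|},\qquad\|\jb x^\theta\nabla^j\psi(H/N^2)\|_{L^q\to L^q}\lesssim N^{\theta+j}.
\end{equation}
From this and H\"older's inequality we get, when $\frac1q=\frac1{q_1}+\frac1{q_2}$,
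\begin{equation}\label{besov}
\|g\|_{B^\gamma_q}\lesssim\sup_NN^\gamma\|P_Ng\|_q,\qquad\|gh\|_{B^\gamma_q}\lesssim\|g\|_{B^\gamma_{q_1}}\|h\|_{B^\gamma_{q_2}}.
\end{equation}
We also recall the dispersive and Strichartz estimates (see \cite[Section 2]{De12}):
\begin{equation}\label{str}
\|U(t)\|_{L^{q'}\to L^q}\lesssim|\sin2t|^{\frac2q-1},\qquad\|U(t)g\|_{L^r_tL^q_x}\lesssim\|g\|_2,
\end{equation}
where $2\leq q<\infty$ and $\frac1r+\frac1q=\frac12$. The next lemma is the well-known local smoothing estimate.

\begin{lemma}\label{smooth}
If $\varphi=U(t)P_Ng$ and $R\geq1$, then
\[
\int_0^T\!\!\int_{|x|\leq R}\big(|\varphi|^2+N^{-2}|\nabla\varphi|^2\big)\dd x\dd t\lesssim\frac RN\|g\|_2^2 .
\]
\end{lemma}
\begin{proof}
By orthogonality over a period, we may assume $g=\sum_{j+l=n}c_jh_j(x_1)h_l(x_2)$, where $n+1\sim N^2$ and the $h_j$ are the Hermite functions. We have $|h_j(x)|\lesssim\jb j^{-1/4}$ for $|x|\leq\sqrt j$ (see \cite[Chapter 1]{Th93}), so $\int_{-R}^Rh_j^2\lesssim R\jb j^{-1/2}$. For the part of $g$ with $j\geq n/2$, integrate over the strip $|x_1|\leq R$ and use orthogonality in $x_2$. The other part is symmetric. Finally, each partial derivative of $g$ is a sum of two eigenfunctions of adjacent levels, with norms $\lesssim N\|g\|_2$.
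\end{proof}

Let $\|F\|_{\XX^{s,b}}=\|U(-t)F(t)\|_{H^b_t(\R,\HH^s)}$. Functions on $[0,T]$ are extended by zero.

\begin{lemma}\label{vlem}
For $0<b,\theta<\frac12$ we have
\begin{gather}
\|w\|_{L^6_tL^3_x}+\|w\|_{\XX^{0,b}}\lesssim\|w\|_V,\qquad\|\I F\|_V\lesssim\|F\|_{\XX^{0,-b}},\label{v1}\\
\|P_N\I F\|_V\lesssim\min\big(N^{-\theta}\|\jb x^\theta F\|_{L^2_{t,x}},\ N^{-1/2}\|\jb xF\|_{L^2_{t,x}}\big),\label{v2}\\
\|P_N\I F\|_V+N^{-1}\|P_N\I F\|_*\lesssim\|P_NF\|_{L^1_tL^2_x}.\label{v3}
\end{gather}
\end{lemma}
\begin{proof}
Let $g(t)=U(-t)w(t)$ and $\|w\|_V=1$. By \cite[Corollary 2.6]{HHK}, $g$ is a combination, with bounded $\ell^1$ norm, of step functions whose values $c_j$ satisfy $\sum\|c_j\|_2^6=1$. So \eqref{str} gives the $L^6_tL^3_x$ bound. Also $\int\|g(t+\delta)-g(t)\|_2^2\dd t\lesssim|\delta|$, which gives the $H^b$ bound. This last argument applies to step functions with $\sum\|c_j\|_2^2=1$, so duality gives the second part of \eqref{v1}. By the dual of Lemma \ref{smooth}, the increment of $U(-t)P_N\I F$ over an interval $J$ is bounded by the right side of \eqref{v2} with norms on $J$. We square and sum over $J$. Estimate \eqref{v3} follows from \eqref{bern}.
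\end{proof}

\section{Construction of Gibbs measure}\label{gib}

\subsection{Wick powers}
We use hypercontractivity, the product formula for Wick powers, and Gaussian concentration without further comment; see \cite{Ja} for the first two.

\begin{lemma}\label{sup}
Let $R\geq2$. Let $\Xi(\xi)$, $\xi\in D\subset\R^n$, be a polynomial of degree $k$ in at most $R^C$ of the Gaussians. Suppose its coefficients $c(\xi)$ lie in a Hilbert space, with $\|c(\xi)\|\leq R^C\jb\xi^{-1}$ and $\|c(\xi)-c(\xi')\|\leq R^C|\xi-\xi'|^{1/2}$. If $\E\|\Xi(\xi)\|^2\leq B^2$ on $D$, where $B\geq R^{-C}$, then for $r<\infty$
\[
\big\|\sup_D\|\Xi\|\,\big\|_{L^r(\Omega)}\lesssim B(\log R)^{k/2}.
\]
\end{lemma}
\begin{proof}
Up to an error $O(B)$ in $L^r(\Omega)$, the supremum is a maximum over a net of $R^{C'}$ points. Apply hypercontractivity with exponent $r+\log R$.
\end{proof}

In our applications the coefficients are built from eigenfunctions and kernels of frequency $\lesssim R$. The hypotheses on $c(\xi)$ then follow from \eqref{k2}, and we only check second moments.

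Let $z=U(t)f$. From now on $W_M$ denotes any one of the $W_M^{j,l}(z)$ of degree at most $p+1$. If $G_{M,L}(t)$ is the kernel of $S_MS_LH^{-1}U(t)$, then
\begin{equation}\label{cov}
\E\big[W_M(t,x)\overline{W_L(s,y)}\big]=j!\,l!\,\big(G_{M,L}^j\overline{G_{M,L}}^{\,l}\big)(t-s,x,y).
\end{equation}
By \eqref{k2} and Cauchy-Schwarz,
\begin{equation}\label{sigma}
\sigma_M(x)\lesssim\sum_{N\leq M}\jb{x/N}^{-6},\qquad|G_{M,L}|\lesssim\log M\quad(L\leq M).
\end{equation}

\begin{lemma}\label{wick}
There are a constant $C_0$ and a lower semicontinuous function $A_1\geq1$ of $f\in\HH^{-2}$, with all moments finite, such that for all $t$, $0<\gamma<1$ and $2\leq L\leq M$,
\begin{equation}\label{w1}
\|W_M\|_\infty\leq A_1(\log M)^{C_0},\qquad\Big|\int(W_M-W_L)g\Big|\lesssim A_1\frac{(\log L)^{C_0}}{L^{\gamma}}\|g\|_{B^\gamma_1}.
\end{equation}
So when $A_1<\infty$, the limit $W_\infty$ exists in $(B_1^\gamma)^*$. For $L\leq M\leq\infty$ and $1\leq q\leq\infty$,
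\begin{equation}\label{w2}
\|P_N(W_Mg)\|_2+L^{\gamma/2}\|P_N((W_M-W_L)g)\|_2\lesssim A_1N^{1+\gamma}\|g\|_{B^\gamma_q}.
\end{equation}
\end{lemma}
\begin{proof}
Degree zero is trivial. Otherwise let $D_M=W_{2M}-W_M$. By \eqref{cov} and \eqref{k2}, its covariance at equal times is $\lesssim(\log M)^p\jb{M(x-y)}^{-3}$. Let $\Delta_L$, $L\geq1$, be the Euclidean Littlewood-Paley projections. Schur's test gives $\E|\Delta_LD_M(t,x)|^2\lesssim(\log M)^p(L/M)^2$. By Lemma \ref{sup}, and since $M$ is dyadic,
\[
A_1=1+\sup_{M,j,l}(\log M)^{-C_0}\Big(\|W_M\|_{L^\infty_{t,x}}+\sup_{L\leq M}\tfrac ML\|\Delta_LD_M\|_{L^\infty_{t,x}}\Big)
\]
has all moments finite if $C_0$ is large. Here $t$ ranges over a period. Then
\[
\Big|\int D_Mg\Big|\lesssim A_1(\log M)^{C_0}\sum_L\min(1,L/M)L^{-\gamma}\|g\|_{B^\gamma_1},
\]
and summation gives \eqref{w1}. Estimate \eqref{w2} follows by duality, because $\|gP_N\varphi\|_{B_1^\gamma}\lesssim N^{1+\gamma}\|g\|_{B^\gamma_q}\|\varphi\|_2$ by \eqref{bern} and \eqref{besov}.
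\end{proof}

\subsection{The measure}

\begin{proposition}\label{measure}
Part (1) of Theorem \ref{main} holds. Moreover, for $0<\delta<1$:

(a) There are random pairs $(f_M,h_M)$ such that $f_M$ has law $\mu$, $f_M+h_M$ has law $\nu_M$, and $\sup_M\E\|h_M\|^2_{\HH^{1-\delta}}<\infty$.

(b) Let $\mathcal{G}\subset\HH^{-2}$ be compact with $\mu(\mathcal{G})\geq\frac12$, and let $\mathcal{G}_\lambda=\mathcal{G}+\{\|h\|_{\HH^{1-\delta}}\leq\lambda\}$. Then $\nu_M(\mathcal{G}_\lambda^c)\leq Ce^{-c\lambda^2}$, uniformly in $M$.
\end{proposition}

\begin{proof}
\emph{Step 1: an entropy formula.} Let $\BB_t$, $0\leq t\leq1$, be the series \eqref{random} with $g_k$ replaced by normalized complex Brownian motions. A \emph{drift} is an adapted process $\theta$ with values in the span of finitely many $e_k$, and with finite cost $\E\int_0^1\|\theta\|_{\HH^1}^2\dd t$. We use F\"ollmer's theorem \cite[Proposition 1 and Theorem 2]{Le}. It states that the relative entropy $\Ent(\pi|\mu)$ of the law $\pi$ of $\BB_1+\int_0^1\theta$ is at most the cost of $\theta$. Conversely, if $\mathrm{d}\pi/\mathrm{d}\mu$ is bounded and depends on finitely many coordinates, then on some filtered probability space $\pi$ is realized by a drift with equality.

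By \eqref{shift},
\begin{equation}\label{expand}
\VV_M(f+h)=\VV_M(f)+2\re\jb{S_MF_M(f),h}+R_M(f,S_Mh).
\end{equation}
Here $R_M(f,g)$ is $\frac1{m+1}\|g\|_{p+1}^{p+1}$ plus a linear combination of terms $\int W_M(0)g^i\bar g^{k-i}$ with $2\leq k\leq p$. Define
\[
\Theta_M(t)=H^{-1}\E[S_MF_M(\BB_1)\,|\,\BB_t],\qquad y_M=-\int_0^1\Theta_M\dd t .
\]
By \eqref{w2} with $g=1$, $\Theta_M(t)$ converges in $L^r(\Omega,\HH^{1-\delta})$ for all $r<\infty$ and $\delta>0$, uniformly in $t$. So $y_M$ converges there to some $y$.

Write $\theta=\ell-\Theta_M$ and $\kappa=\int_0^1\ell\dd t$, so that $\pi$ is the law of $\BB_1+y_M+\kappa$. Put
\[
g=S_M(y_M+\kappa),\qquad\JJ_M(\ell)=\E\Big[R_M(\BB_1,g)+\int_0^1\|\ell\|^2_{\HH^1}\dd t\Big].
\]
We have $\E\VV_M(\BB_1)=0$. Since $\theta$ is adapted, the linear term in \eqref{expand} has mean $2\E\int\re\jb{\Theta_M,\theta}_{\HH^1}$. Complete the square in $\Ent(\pi|\nu_M)=\Ent(\pi|\mu)+\int\VV_M\dd\pi+\log\mathcal{Z}_M$. This gives
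\begin{equation}\label{ent}
\Ent(\pi|\nu_M)\leq\JJ_M(\ell)-j_M,\qquad j_M=\E\int_0^1\|\Theta_M\|_{\HH^1}^2\dd t-\log\mathcal{Z}_M,
\end{equation}
with equality for F\"ollmer's drift.

\emph{Step 2: coercivity.} Let $\QQ(g)=1+\|g\|^2_{\HH^{1/2}}+\|g\|_{p+1}^{p+1}$ and $2\leq k\leq p$. Interpolation gives $\|P_Ng\|_k\lesssim N^{-c}\QQ^{1/k}$, and \eqref{bern} gives $\|P_Ng\|_k\lesssim N\QQ^{1/(p+1)}$. A geometric mean with small weight on the second bound yields
\begin{equation}\label{sub}
\|g\|_{B^\gamma_k}^k\lesssim\QQ(g)^{1-c}
\end{equation}
for some small $\gamma,c>0$. By \eqref{w1} and \eqref{besov}, the lower order terms of $R_M$ are $O(A_1\QQ^{1-c})$. Young's inequality now gives
\begin{equation}\label{coer}
\E\Big[\QQ(g)+\int_0^1\|\ell\|_{\HH^1}^2\dd t\Big]\leq C\JJ_M(\ell)+C',
\end{equation}
and also $j_M\leq\JJ_M(0)\leq C$. Let $\ell_M,\kappa_M$ correspond to F\"ollmer's drift for $\pi=\nu_M$. Then $\JJ_M(\ell_M)=j_M$, so $j_M$ is bounded, and (a) holds with $f_M=\BB_1$ and $h_M=y_M+\kappa_M$.

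For (b), note that $\mathcal{G}_\lambda$ is compact, so its complement is an increasing union of sets $\mathcal{S}$ that depend on finitely many coordinates. Take F\"ollmer's drift for $\pi=\nu_M(\cdot|\mathcal{S})$. When $\BB_1\in\mathcal{G}$ we must have $\|y_M+\kappa\|_{\HH^{1-\delta}}>\lambda$. So \eqref{ent} and \eqref{coer} give $\lambda^2\lesssim1+\log(1/\nu_M(\mathcal{S}))$, which proves (b).

\emph{Step 3: convergence.} Let $M'\geq2M$, and test $\JJ_{M'}$ with $S_M\ell_M$. The function $g=S_M(y_M+\kappa_M)$ is then replaced by $g+e$, where $e=S_{M'}y_{M'}-S_My_M$. For small $\delta$, Sobolev embedding, \eqref{w1} and \eqref{sub} give
\[
|R_{M'}(\BB_1,g+e)-R_M(\BB_1,g)|\lesssim A_1\big(M^{-c}+\|e\|_{\HH^{1-\delta}}+\|e\|_{\HH^{1-\delta}}^{p+1}\big)\QQ(g)^{1-c}.
\]
By H\"older's inequality and \eqref{coer}, $j_{M'}\leq\JJ_{M'}(S_M\ell_M)\leq j_M+o(1)$ as $M\to\infty$, uniformly in $M'$. Hence $j_M$ converges. By \eqref{ent} and Pinsker's inequality, $\nu_{M'}$ is $o(1)$-close in total variation to the law of $\BB_1+y_{M'}+S_M\kappa_M$. This variable is $o(1)$-close in $L^2(\Omega,\HH^{-2})$ to $\BB_1+y_M+\kappa_M$, whose law is $\nu_M$. Thus $\nu_M$ is Cauchy in the Prokhorov metric, and has a limit $\nu$.

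\emph{Step 4: singularity.} Take a limit point of the laws of $(\BB,y_M,\kappa_M)$. It represents $\nu$ as the law of $u=\BB_1+y+\kappa$, with $\kappa\in\HH^1$ almost surely. Let
\[
a_M=\iint(S_MH^{-1})(x,x')^{p+1}\dd x\dd x'.
\]
By Mehler's formula $H^{-1}(x,x')\gtrsim1$ for $|x-x'|\leq\jb x^{-1}$. So this kernel is not in $L^{p+1}(\R^4)$, and $a_M\to\infty$. By \eqref{cov} and the $L^{p+1}$ boundedness of $S_M$,
\[
\E\VV_M(\BB_1)^2+\E\|S_MF_M(\BB_1)\|_{\HH^{-1}}^2\lesssim a_M,\qquad\E\jb{S_MF_M(\BB_1),y}=-c_pa_M,
\]
with $c_p>0$. Now differentiate $\jb{S_MF_M(\BB_1),\Theta_{M'}(t)}$ in a unit Cameron-Martin direction. Each resulting term is the integral of a Wick power (or of its conditional expectation) against two factors. One is bounded in $\HH^1$, and the other is $S_M\Theta_{M'}(t)$ or $S_{M'}\Theta_M(1)$. By \eqref{w1} and \eqref{besov}, the norm of the gradient is therefore bounded in $L^2(\Omega)$. The Gaussian Poincar\'e inequality shows that $\jb{S_MF_M(\BB_1),y}$ has bounded variance. Finally $R_M(\BB_1,S_M(y+\kappa))$ is almost surely bounded. By \eqref{expand}, $\VV_M/a_M$ tends to $-2c_p$ in $\nu$-probability, whereas it tends to $0$ in $\mu$-probability.
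\end{proof}

\section{Multilinear analysis}\label{multi}

Fix $T\geq1$ and $0<\alpha\leq\frac1{100p}$, and set
\[
\beta=\frac\alpha{10p},\qquad a=\frac{1-\alpha}2,\qquad C_*=\Big\lceil\frac{20}\beta\Big\rceil .
\]
To each $N$ we attach a dyadic number $K\sim(\log N)^{2(C_0+1)/\alpha}$ and the weight $\rho(x)=\min(1,\jb x/N)^a$. By \eqref{shift},
\[
\I S_MF_M(z+v)=Y_M+\LL_Mv+\NN_M(v).
\]
Here $Y_M=\I S_MF_M(z)$. The term $\LL_Mv$ is a combination of two terms $\I S_M(W_M\,S_Mv^\pm)$ with $\deg W_M=p-1$, and $\NN_M$ collects the terms of degree $2,\dots,p$ in $v$. Put $Z_M=\LL_MY_M$.

\begin{proposition}\label{stoch}
There is a lower semicontinuous function $A\geq A_1$ on $\HH^{-2}$, finite $\mu$-almost everywhere, such that the following holds with $\deg W_M=p-1$. For $M\leq N^{C_*}$ and all $w$,
\begin{align}
\|P_NY_M\|_{L^\infty_tL^2_x}+N^{1/2}\|P_NY_M\|_*&\leq AN^\beta,\label{aY}\\
N^{1/2}\|P_NZ_M\|_V+\|P_NZ_M\|_*&\leq AN^\beta,\label{aZ}\\
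\|P_N\I(W_Mw^\pm)\|_*&\leq AN^{3\alpha}\|w\|_{V^{1/2-2\alpha}}.\label{aL}
\end{align}
For $M\leq NK^3$ and all $g$,
\begin{equation}\label{acell}
\|\rho^{-1}W_M\,U(t)P_Ng\|_{L^2_{t,x}}\leq A(\log N)^{1/4}\|g\|_2 .
\end{equation}
\end{proposition}

We take for $A$ the least admissible constant. It is a supremum of continuous functions of $f$, so only its finiteness has to be proved.

\subsection{Second moments}
Let $\epsilon>0$ be small and $b=\frac12-\epsilon$. We write $\lessapprox$ for an inequality that holds up to a factor $C_\epsilon N^{C\epsilon}(\log M)^C$, with $C$ depending only on $p$. Let $\Gamma=\sum_{L,L'\leq M}|G_{L,L'}|$, which is symmetric in $x,y$ and even in $t$. For each $t$, up to powers of $\log M$,
\begin{equation}\label{gamma}
\Gamma\lesssim1,\qquad\int\Gamma^2\dd y\lesssim\jb x^{-2}\jb{x/M}^{-2},\qquad\iint\jb x^2\Gamma^2\jb y^{-2}\dd x\dd y\lesssim1 .
\end{equation}
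The first bound is \eqref{sigma}. By unitarity and \eqref{k2}, $\int|G_{L,L'}|^2\dd y\lesssim\sum_{N\leq M}N^{-2}\jb{x/N}^{-6}$, which gives the second. Since $\jb xH^{-1/2}$ is bounded on $L^2$, the squared Hilbert-Schmidt norm of $\jb xG_{L,L'}\jb y^{-1}$ is $\lesssim\int\sigma_L\jb y^{-2}$, which gives the third.

\begin{lemma}\label{second}
Let $\phi$ be a deterministic function on $[0,T]\times\R^2$, let $\deg W_M=k\geq2$, and let $1\leq L\leq M$. Up to powers of $\log M$,
\begin{align}
\E\Big|\iint W_M\phi\Big|^2&\lesssim\|\jb x^{-1}\phi\|^2_{L^1_tL^2_x},\label{b1}\\
\E\Big|\iint(W_M-W_L)\phi\Big|^2&\lesssim L^{4\epsilon-2}\|\jb x^{-1}\phi\|^2_{L^2_{t,x}}\qquad\text{if }k\geq3,\label{b2}\\
\E\|P_N(W_M\phi)\|^2_{\XX^{0,-b}}&\lesssim N^{4\epsilon}\|\jb x^{-1}\phi\|^2_{L^2_{t,x}},\label{b3}\\
\E\|P_N((W_M-W_L)\phi)\|^2_{\XX^{0,-b}}&\lesssim NL^{4\epsilon-2}\|\phi\|^2_{L^2_{t,x}}.\label{b4}
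\end{align}
\end{lemma}
\begin{proof}
By \eqref{cov}, the covariance of $W_M$ is $O(\Gamma^k)$. By \eqref{k1}, the kernels $G_{M,M}-G_{M,L}$ and $G_{M,L}-G_{L,L}$ are $O(\omega)$, where $\omega(t)=\sum_{N'>L}N'^{-2}\omega_{N'}(t)$. So the covariance of $W_M-W_L$ is $O(\omega\Gamma^{k-1})$. Note that
\[
\int_{-T}^T|t|^{-2\epsilon}\omega_N\dd t\lesssim N^{4\epsilon},\qquad\int_{-T}^T|t|^{-2\epsilon}\omega\dd t\lesssim L^{4\epsilon-2}.
\]
By Cauchy-Schwarz and \eqref{gamma},
\[
\iint\Gamma^2|\phi(t,x)||\phi(s,y)|\dd x\dd y\lesssim\|\jb x^{-1}\phi(t)\|_2\|\jb x^{-1}\phi(s)\|_2 .
\]
Integrating in $s$ and $t$ gives \eqref{b1} and \eqref{b2}.

The quadratic form $\|P_NF\|^2_{\XX^{0,-b}}$ has kernel $\mathsf{b}(t-s)\mathsf{K}(t-s,x,y)$. Here $|\mathsf{b}(t)|\lesssim|t|^{-2\epsilon}$ is a Bessel kernel, and $\mathsf{K}(t)$ is the kernel of $P_N^2U(t)$. The bound $|\mathsf{K}|\lesssim\omega_N$ gives \eqref{b3} in the same way. For \eqref{b4}, use Schur's test with $\int\Gamma|\mathsf{K}|\dd y\leq\|\Gamma\|_{L^2_y}\|\mathsf{K}\|_{L^2_y}\lesssim N$.
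\end{proof}

\subsection{Proof of \eqref{aY}--\eqref{aL}}
We prove second moment bounds for all finite $M$ and $N$, with losses of type $\lessapprox$. Lemma \ref{sup} then handles the suprema in $t,t',x$. When $M\leq N^{C_*}$ the total loss is $N^{C\epsilon}$, and there are $O(\log N)$ such $M$. Taking $\epsilon$ small compared with $\beta$, we conclude by Chebyshev's inequality and the Borel-Cantelli lemma.

Let $L\geq1$ be the largest dyadic number $\leq N^{1-\epsilon}$. Split $W_M=W^\flat+W^\sharp$, where $W^\flat=W_{\min(L,M)}$. For positive degree, \eqref{k2} and the Leibniz rule give
\[
\|H^nW^\flat\|_2+\|H^nW^\flat S_{2L}\|_{L^2\to L^2}\lesssim_nL^{2n+C}(1+\|S_{2L}f\|_2)^p,
\]
with $C$ independent of $n$. Taking $n$ large,
\begin{equation}\label{negl}
\E\sup_t\big(\|P_NW^\flat\|_2^2+\|P_NW^\flat S_{2L}\|^2_{L^2\to L^2}\big)\lesssim N^{-100}.
\end{equation}
For $i\in\{0,1,2\}$ we have $(U(t')P_NS_M^i\I F)(t,x)=\iint\phi F\dd s\dd y$, where
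\[
\phi(s,y)=-\ii\,\mathbf{1}_{[0,t]}(s)\,\big(P_NS_M^iU(t+t'-s)\big)(x,y).
\]
Lemmas \ref{kernel} and \ref{smooth} give
\begin{equation}\label{phi}
\begin{gathered}
\|\phi\|_{L^2_{s,y}}\lesssim N,\qquad\|\jb y^{-1}\phi\|_{L^2_{s,y}}\lesssim N^{1/2},\\
\|\phi\|_{L^1_sL^\infty_y}\lesssim\log N,\qquad\int|\phi|^2\dd x\lesssim N^2\jb{y/N}^{-2}.
\end{gathered}
\end{equation}

\emph{The term $Y_M$.} The part $W^\flat$ is negligible by \eqref{negl}. Apply \eqref{b2} to $W^\sharp$, with the second and the fourth bound in \eqref{phi}. This gives
\begin{equation}\label{y2}
\E|U(t')P_NY_M(t,x)|^2\lessapprox N^{-1},\qquad\E\|P_NY_M(t)\|_2^2\lessapprox1,
\end{equation}
and hence \eqref{aY}. Using the first bound for $|x|\leq N$ and the second elsewhere, we also get
\begin{equation}\label{y3}
\E\|\jb x^{-1}P_NY_M(t)\|_2^2\lessapprox N^{-1}.
\end{equation}
The same bounds hold for $S_MY_M$.

\emph{The estimate \eqref{aL}.} Let $s=\frac12-2\alpha-\epsilon$, so that $\|w\|_{\XX^{s,b}}\lesssim\|w\|_{V^{1/2-2\alpha}}$ by \eqref{v1}. It suffices to bound $(W_M\phi)^\pm$ in $\XX^{-s,-b}$. At frequencies $N'>L$ we use \eqref{b3}. At frequencies $N'\leq L$ we use \eqref{b4} for $W^\sharp$, and the adjoint of \eqref{negl} for $W^\flat$. By \eqref{phi},
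\[
\E\|(W_M\phi)^\pm\|^2_{\XX^{-s,-b}}\lessapprox\sum_{N'>L}N'^{\,4\epsilon-2s}N+\sum_{N'\leq L}N'^{\,1-2s}L^{-2}N^2\lessapprox N^{4\alpha},
\]
which is better than required.

\emph{The term $Z_M$.} We must estimate $P_NS_M\I$ applied to $W_M\cdot(S_MY_M)^\pm$. Expand the product of the Wick power of degree $p-1$ at $(t,x)$ with the Wick power of degree $p$ at $(s,y)$ inside $Y_M$. A term with $j$ contractions, $0\leq j\leq p-1$, is a multiple Wiener integral. Symmetrization does not increase the norm of its kernel. So in any Hilbert seminorm, its second moment is bounded by a constant times that of the decoupled expression
\[
F_j=W_M^{(p-1-j)}\,\tilde Y_j,\qquad\tilde Y_j(t,x)=\int_0^t\!\!\int\mathsf{k}_j(t-s,x,y)\tilde W_M^{(p-j)}(s,y)\dd y\dd s .
\]
Here superscripts denote degrees, $\tilde W$ is built from an independent copy of $f$, and $|\mathsf{k}_j|\lesssim\omega_M\Gamma^j$ by \eqref{k1}.

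For $j=0$, $\tilde Y_0$ is an independent copy of $(S_MY_M)^\pm$, and we condition on it. Write
\[
F_0=W_M(1-S_L)\tilde Y_0+W^\sharp S_L\tilde Y_0+W^\flat S_L\tilde Y_0 .
\]
Use \eqref{b3} and \eqref{y3} for the first term, \eqref{b4} and \eqref{y2} for the second, and \eqref{negl} for the third. We get $\E\|P_NF_0\|^2_{\XX^{0,-b}}\lessapprox N^{-1}$, which controls the $V$ norm by \eqref{v1}. By \eqref{b1}, \eqref{phi} and \eqref{y3},
\[
\E\Big|\iint\phi F_0\Big|^2\lessapprox\|\phi\|^2_{L^1_sL^\infty_y}\sup_s\E\|\jb y^{-1}\tilde Y_0(s)\|_2^2\lessapprox1,
\]
which controls the $*$ norm.

For $j\geq1$ we claim that $\E\|\jb x\tilde Y_j(t)\|_2^2\lessapprox1$. If $j\geq2$, Minkowski's inequality and \eqref{gamma} give $\|\tilde Y_j(t,x)\|_{L^2(\Omega)}\lessapprox\jb x^{-2}\jb{x/M}^{-2}$, and the claim follows. If $j=1$, then \eqref{b1} gives
\[
\|\tilde Y_1(t,x)\|_{L^2(\Omega)}\lessapprox\int_0^t\omega_M(t-s)\|\jb y^{-1}\Gamma(t-s,x,y)\|_{L^2_y}\dd s,
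\]
and the claim follows from the last bound in \eqref{gamma}. By independence, $\E\|\jb xF_j(t)\|_2^2\lessapprox1$. The $V$ norm is now controlled by \eqref{v2}. For the $*$ norm, \eqref{k2} gives $\|S_{2N}F_j\|_1\lesssim(\log N)\|\jb xF_j\|_2$. Since $\iint\phi F_j=\iint\phi\,S_{2N}F_j$, \eqref{phi} yields $\E|\iint\phi F_j|^2\lessapprox1$. This proves \eqref{aZ}.

\subsection{Proof of \eqref{acell}}
By \eqref{w1} we may assume that $N$ is large. Let $\varphi=U(t)P_Ng$ with $\|g\|_2=1$, and let $e=|\varphi|^2+N^{-2}|\nabla\varphi|^2$. On $[0,T+1]$, Lemma \ref{smooth} gives
\begin{equation}\label{rho}
\iint\rho^{-2}e\lesssim1,\qquad\iint_{|x|\leq N/K}\rho^{-2}e\lesssim K^{-\alpha}.
\end{equation}
By \eqref{w1} and the choice of $K$, the region $|x|\leq N/K$ contributes $O(A_1)$.

Put $r=2(p-1)$ and $R=K^{r+4}$. Cover the remaining region by a grid of cells $J\times Q$, where $J$ is an interval of length $R/N^2$ and $Q$ is a square of side $R/N\leq1$. On these cells $\sigma_M\lesssim\log K$ by \eqref{sigma}, so
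\[
|W_M|^2\lesssim|S_Mz|^r+(\log K)^{p-1}.
\]
Test the identity $\partial_t|\varphi|^2=-2\operatorname{div}\operatorname{Im}(\bar\varphi\nabla\varphi)$ against a cutoff adapted to $Q$. We find
\[
\sup_{t\in J}\int_Q|\varphi|^2\lesssim\frac1{|J|}\iint_{J\times2Q}|\varphi|^2+\frac NR\iint_{J\times2Q}|\varphi||\nabla\varphi|\lesssim\frac1{|J|}\iint_{J\times2Q}e .
\]
Define the seminorm $[\zeta]=(|J|^{-1}\int_J\|\zeta(t)\|^r_{L^\infty(Q)}\dd t)^{1/r}$. Since $\rho$ is essentially constant on $2Q$,
\[
\iint_{J\times Q}\rho^{-2}|S_Mz|^r|\varphi|^2\lesssim[S_Mz]^r\iint_{J\times2Q}\rho^{-2}e .
\]
Let $\mathfrak{m}_N$ be the supremum of $[S_Mz]$ over all cells and all $M\leq NK^3$. By \eqref{rho}, it suffices to show that almost surely $\mathfrak{m}_N^r=O((\log N)^{1/2})$. As $N$ is dyadic, this follows from Borel-Cantelli once we know that
\begin{equation}\label{mN}
\|\mathfrak{m}_N\|_{L^n(\Omega)}\lesssim_{n,\epsilon}K^{2\epsilon}\qquad\text{for all }n<\infty,\ \epsilon>0.
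\end{equation}

By \eqref{k2} and \eqref{w1}, $|S_Lz|=|S_{2L}S_Lz|\lesssim A_1(\log L)^{C_0}\jb{x/L}^{-1}$. So frequencies up to $N/K^2$, and cells in $|x|\geq NK^4$, contribute $O(A_1)$. It remains to bound $[P_Lz]$ for $O(N^C)$ cells and for the $O(\log K)$ values $N/K^2\leq L\leq NK^3$.

The fields $P_Lz$ and $L^{-1}\nabla P_Lz$ have bounded variance. Sobolev embedding $W^{1,n}\subset L^\infty$ on squares of side $1/L$ therefore gives, for large $n$,
\[
\E[P_Lz]\lesssim(LR/N)^{2/n}\leq K^\epsilon .
\]
By \eqref{bern} and \eqref{str}, $\|U(t)P_LH^{-1/2}g\|_{L^r_tL^\infty_x}\lesssim L^{-2/r}\|g\|_2$. So $[P_Lz]$ is a Lipschitz function of $(g_k)$, with constant $\lesssim(|J|L^2)^{-1/r}\leq K^{-1}$. By Gaussian concentration, its maximum over the cells is $O(K^\epsilon+K^{-1}\sqrt{\log N})$ in every $L^n(\Omega)$. Summing over $L$ gives \eqref{mN}. This completes the proof of Proposition \ref{stoch}. \qed

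\begin{corollary}\label{allM}
If $A<\infty$, then \eqref{aY}--\eqref{aL} hold for all $M\leq\infty$, with $CA^2$ in place of $A$.
\end{corollary}
\begin{proof}
Let $M>L=N^{C_*}$, so that $P_NS_M=P_NS_L=P_N$. By \eqref{w2} with $\gamma=\beta$ and \eqref{v3}, replacing $W_M$ by $W_L$ in \eqref{aY} or \eqref{aL} makes an error $O(AN^{-6})$. So these two bounds hold with constant $CA$. Together with \eqref{w2} for $\gamma=\frac12$, this gives, for all $N'$,
\[
\|P_{N'}(S_MY_M-S_LY_L)\|_{L^\infty_{t,x}}\lesssim A\min(N'^{\,\beta-1/2},N'^3L^{-1/4}).
\]
Hence $S_MY_M=O(A)$ and $S_MY_M-S_LY_L=O(AL^{-1/80})$ in $L^\infty_tB^{1/4}_\infty$. By \eqref{w2} and \eqref{v3}, $P_N(Z_M-Z_L)$ is $O(A^2N^3L^{-1/80})$ in both the $V$ and the $*$ norm.
\end{proof}

\section{Local well-posedness results}\label{lwp}

This section is deterministic. We assume $A(f)\leq A_0$. Constants may depend on $A_0$, but not on $M\leq\infty$. The estimates hold on any $[0,\tau]\subset[0,T]$, and we indicate the interval by writing, for instance, $V(\tau)$.

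\subsection{The linear and nonlinear terms}

\begin{lemma}\label{linear}
Let $\frac14\leq s'<s\leq\frac12-\alpha$ and $n\geq1$. Then
\begin{equation}\label{neumann}
\|\LL_M^n\|^2_{V^s\to V^{s'}}\leq\frac{C^n}{n!}\Big(\frac n{s-s'}\Big)^{n/2}.
\end{equation}
The operators $\LL_M$ and $(1-\LL_M)^{-1}:=\sum_{n\geq0}\LL_M^n$ are bounded from $X_\alpha$ to $X_{2\alpha}$, and $1-\LL_M$ is injective on $X_{2\alpha}$.
\end{lemma}
\begin{proof}
Write $|g|_s=\sup_LL^s\|P_Lg\|_2$. We claim that for $\varphi=U(t)P_Ng$ with $\|g\|_2\leq1$, and any interval $J\subset[0,T]$,
\begin{equation}\label{claim}
\int_J\Big|\int W_Mw^\pm\bar\varphi\dd x\Big|\dd t\lesssim(\log N)^{1/4}N^{-s}\Big(\int_J|w(t)|_s^2\dd t\Big)^{1/2},
\end{equation}
uniformly in $\frac14\leq s\leq\frac12-\alpha$. By \eqref{w2} we may assume that $N$ is large and $M\leq N^{C_*}$. Put $w_1=S_{N/K}w$ and $w_2=w-w_1$. By \eqref{bern}, $\|\rho P_Lw\|_2\lesssim\min(1,L/N)^aL^{-s}|w|_s$. Since $a-s\geq\alpha/2$, we get
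\[
\|\rho w\|_2\lesssim N^{-s}|w|_s,\qquad\|\rho w_1\|_2\lesssim K^{-\alpha/2}N^{-s}|w|_s .
\]
Also, by \eqref{besov},
\[
\|w_2^\pm\bar\varphi\|_{B^{1/4}_1}\lesssim N^{1/4}(N/K)^{-s}|w|_s .
\]
If $M\leq NK^3$, the first of these three bounds and \eqref{acell} give \eqref{claim}. Otherwise it remains to treat $W_M-W_{NK^3}$. Against $w_1$ we use \eqref{rho} and the first part of \eqref{w1}. Against $w_2$ we use the second part of \eqref{w1}. In place of $(\log N)^{1/4}$ we obtain the factor $(\log N)^{C_0}(K^{-\alpha/2}+K^{s-3/4})\lesssim1$. This proves the claim.

By duality \eqref{claim} bounds the increments of $U(-t)P_N\LL_Mw$. Since $N^{-\delta}(\log N)^{1/4}\lesssim\delta^{-1/4}$, it follows that
\[
\|\LL_Mw\|^2_{V^{s-\delta}(t)}\leq C\delta^{-1/2}\int_0^t\|w\|^2_{V^s(t')}\dd t'.
\]
Iterating $n$ times with $\delta=(s-s')/n$ gives \eqref{neumann}. The norms in \eqref{neumann} are summable in $n$. This gives the bounds from $V^{1/2-\alpha}$ to $V^{1/2-2\alpha}$, and also injectivity. The $*$ norms are controlled by \eqref{aL}, Corollary \ref{allM} and the identity $(1-\LL_M)^{-1}=1+\LL_M(1-\LL_M)^{-1}$.
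\end{proof}

Let $q_0=(1-\alpha/2)^{-1}$, and define a Banach space $E=E(\tau)$ by
\[
\|v\|_E=\sum_N\sum_{k=2}^p\Big(N^{a/k}\|P_Nv\|_{L^{4k}_tL^{2k}_x}+N^\beta\|P_Nv\|_{L^\infty_tL^{kq_0}_x}\Big).
\]
This norm is continuous in $\tau$, and $E\subset\mathcal{C}([0,\tau],\HH^{-1})$ by \eqref{bern}. For some $c>0$,
\begin{equation}\label{embed}
\|P_Nv\|_E\lesssim N^{-c}\quad\text{if $\|v\|_{X_{2\alpha}}\lesssim1$, or if $v$ obeys the bounds \eqref{aY}.}
\end{equation}
In the first case, interpolate the $L^\infty_{t,x}$ bound with the $L^6_tL^3_x$ and $L^\infty_tL^2_x$ bounds. The two Lebesgue norms in $E$ are then $\lesssim N^{4\alpha-3/(4k)}$ and $\lesssim N^{4\alpha-1/(kq_0)}$. In the second case $\|P_Nv\|_{L^\infty_tL^r_x}\lesssim N^{\beta-1/2+1/r}$. The two terms in $E$ are then $\lesssim N^{\beta-\alpha/(2p)}$ and $\lesssim N^{2\beta-\alpha/4}$.

\begin{lemma}\label{nonlinear}
For $2\leq k\leq p$, any Wick power $W_M$ and any interval $J\subset[0,\tau]$,
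\[
\|\I(\mathbf{1}_JW_Mv_1^\pm\cdots v_k^\pm)\|_{X_\alpha(T)}\lesssim|J|^\alpha\prod_i\|v_i\|_{E(\tau)}.
\]
\end{lemma}
\begin{proof}
Let $g=\prod v_i^\pm$ and $\|v_i\|_E=1$. By \eqref{bern} and \eqref{besov},
\[
\|\jb x^ag\|_{L^4_tL^2_x}+\|g\|_{L^\infty_tB^\beta_{q_0}}\lesssim1.
\]
Apply $P_N$. By \eqref{w2} and \eqref{v3} we may assume $M\leq N^{C_*}$, at the cost of $O(|J|N^{-7})$. Then $|W_M|\lesssim(\log N)^{C_0}$. By \eqref{v2} the $V$ norm is $\lesssim|J|^{1/4}N^{-a}(\log N)^{C_0}$. By \eqref{bern} and \eqref{str}, $\|P_NU(t)\|_{L^{q_0}\to L^\infty}\lesssim N^\alpha|\sin2t|^{\alpha-1}$. So the $*$ norm is $\lesssim|J|^\alpha N^\alpha(\log N)^{C_0}$.
\end{proof}

\subsection{Local solutions}
Consider data $u_0=f+h$ with $h\in\HH^{1-\alpha}$. By \eqref{bern}, $\|U(t)h\|_{X_\alpha}\lesssim\|h\|_{\HH^{1-\alpha}}$. For $v\in E$, the limit $F(z+v)$ exists by \eqref{shift} and \eqref{w2}, and is given by \eqref{shift} with $M=\infty$. Write
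\[
u=z+v,\qquad v=Y_M+w,\qquad w\in X_{2\alpha}.
\]
Equation \eqref{trc}, or \eqref{wnls} if $M=\infty$, becomes $(1-\LL_M)w=U(t)h+Z_M+\NN_M(v)$. The right side is in $X_\alpha$. By Lemma \ref{linear}, solutions of this form correspond exactly to fixed points in $E$ of
\[
\Lambda_Mv=Y_M+(1-\LL_M)^{-1}\big(U(t)h+Z_M+\NN_M(v)\big).
\]
For finite $M$, the function $v=\Phi^t_Mu_0-z$ is such a fixed point.

\begin{proposition}\label{local}
(1) If $\tau\leq T$ and $\|v\|_{E(\tau)},\|v'\|_{E(\tau)}\leq B$, then
\begin{equation}\label{stab}
\|v-v'\|_{E(\tau)}\leq C(B)\|(v-\Lambda_Mv)-(v'-\Lambda_Mv')\|_{E(\tau)}.
\end{equation}
In particular $\Lambda_M$ has at most one fixed point.

(2) If $\|h\|_{\HH^{1-\alpha}}\leq\lambda$ with $\lambda\geq1$, and $\tau\leq c\lambda^{-p/\alpha}$, then $\Lambda_M$ has a fixed point in $E(\tau)$. The function $D=u-U(t)u_0$ satisfies
\begin{equation}\label{incr}
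\|D\|_{E(\tau)}+\|U(\cdot)D(\tau)\|_{E(T)}\lesssim\lambda .
\end{equation}
\end{proposition}
\begin{proof}
(1) Let $d(t)=\|v-v'\|_{E(t)}$, and let $e$ be the norm on the right of \eqref{stab}. Split the time integral in $\NN_M(v)-\NN_M(v')$ at $t$. Lemmas \ref{linear} and \ref{nonlinear} and \eqref{embed} give
\[
d(t+\delta)\leq e+C(B)\big(t^\alpha d(t)+\delta^\alpha d(t+\delta)\big).
\]
Choose $\delta$ with $C(B)\delta^\alpha\leq\frac12$ and iterate from $t=0$.

(2) By the same estimates, $\Lambda_M$ is a contraction on a ball of radius $C\lambda$ in $E(\tau)$, and $\|w\|_{X_{2\alpha}}\lesssim\lambda$. We have $D=Y_M+w-U(t)h$. By the definition of the $*$ norm, $U(\cdot)w(\tau)$ is $O(\lambda)$ in $X_{2\alpha}(T)$, and $U(\cdot)Y_M(\tau)$ obeys the bounds \eqref{aY}. So \eqref{embed} gives \eqref{incr}.
\end{proof}

\subsection{Approximation by the truncated flows}

\begin{proposition}\label{approx}
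Let $M_n\to\infty$, $f_n\to f$ in $\HH^{-2}$ and $h_n\to h$ in $\HH^{1-\alpha}$, with $A(f_n)\leq A_0$. Put $v_n=\Phi^t_{M_n}(f_n+h_n)-U(t)f_n$. Then $v_n$ is bounded in $E(T)$ if and only if the map $\Lambda_\infty$ of $(f,h)$ has a fixed point $v\in E(T)$. In that case $v_n\to v$ in $E(T)$.
\end{proposition}
\begin{proof}
By lower semicontinuity $A(f)\leq A_0$. We mark by $(n)$ the objects attached to $(M_n,f_n,h_n)$, and first show that $\Lambda^{(n)}\to\Lambda_\infty$ uniformly on bounded subsets of $E(T)$.

For fixed $L$, $W_L$ depends continuously on $f$. So \eqref{w1} shows that $W^{(n)}\to W_\infty$ in $(B^\gamma_1)^*$ for every $\gamma$, uniformly in $t$. We use two simple facts. A sequence that is bounded in one of our dyadic norms, and converges after each $P_N$, converges once the power of $N$ in the norm is lowered. Similarly $S_{M_n}\to1$ in operator norm once that power is lowered.

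As in \eqref{w2}, each of $P_NY^{(n)}$, $P_N\LL^{(n)}w$ and $P_N\NN^{(n)}(v)$ then converges in $V$, uniformly for $w$ bounded in $V^{1/4}$ and $v$ bounded in $E$. Hence $S_{M_n}Y^{(n)}$ converges in $L^\infty_tB^{1/4}_\infty$, and so $P_NZ^{(n)}$ converges in $V$. Thus $U(t)h_n+Z^{(n)}+\NN^{(n)}(v)$ converges in $V^{1/3}$. Also $\LL^{(n)}\to\LL_\infty$ in norm from $V^s$ to $V^{s'}$, for $s,s'$ as in Lemma \ref{linear}. By \eqref{neumann} and dominated convergence, $(1-\LL^{(n)})^{-1}$ converges in norm from $V^{1/3}$ to $V^{1/4}$. So $\Lambda^{(n)}v$ converges after each $P_N$, and \eqref{embed} controls the tails.

If $v_n$ is bounded, then $v_n-\Lambda_\infty v_n=(\Lambda^{(n)}-\Lambda_\infty)v_n\to0$. By \eqref{stab}, $v_n$ is Cauchy, and its limit is a fixed point. Conversely, let $v$ be a fixed point. Then \eqref{stab} gives $\|v_n-v\|_{E(\tau)}=o(1)$, uniformly over those $\tau$ for which this norm is at most $1$. The norm is continuous in $\tau$ and is $o(1)$ at $\tau=0$. So we may take $\tau=T$ for large $n$.
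\end{proof}

\section{Global well-posedness and invariance of Gibbs measure}\label{gwp}

We keep $\alpha$ and $T$ fixed. The next bound is a version of Bourgain's argument \cite{Bo94}.

\begin{proposition}\label{apriori}
For large $\lambda$ and all finite $M$,
\[
\nu_M\big(\|\Phi^t_Mu_0-U(t)u_0\|_{E(T)}>\lambda^C\big)\leq Ce^{-c\lambda^2}.
\]
\end{proposition}
\begin{proof}
Choose $A_0$ and a compact set $\mathcal{G}\subset\{A\leq A_0\}$ with $\mu(\mathcal{G})\geq\frac12$. Define $\mathcal{G}_\lambda$ as in Proposition \ref{measure}, with $\delta=\alpha$. Divide $[0,T]$ at the points $t_j=j\tau$, where $\tau\sim\lambda^{-p/\alpha}$ is as in Proposition \ref{local}. Since $\nu_M$ is invariant, all the $\Phi_M^{t_j}u_0$ belong to $\mathcal{G}_\lambda$, outside a set of measure $\lesssim\tau^{-1}e^{-c\lambda^2}$. Let $D_j$ be the function $D$ for the datum $\Phi_M^{t_j}u_0$. For $t\in[t_j,t_{j+1}]$,
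\[
\Phi^t_Mu_0-U(t)u_0=D_j(t-t_j)+\sum_{i<j}U(t-t_{i+1})D_i(\tau).
\]
By \eqref{incr}, the $E(T)$ norm is $\lesssim\lambda\tau^{-2}$.
\end{proof}

We now prove parts (2) and (3) of Theorem \ref{main}. Since $\nu_M$ converges only weakly, we use Skorokhod's theorem, as is done for weak solutions in \cite{BTT18}.

Take $(f_M,h_M)$ from Proposition \ref{measure}(a) with $\delta=\alpha/2$, and let $v_M=\Phi^t_M(f_M+h_M)-U(t)f_M$. By Proposition \ref{apriori}, the laws of
\[
\big(f_M,\ h_M,\ A(f_M),\ \|v_M\|_{E(T)}\big)
\]
are tight on $\HH^{-2}\times\HH^{1-\alpha}\times\R^2$. The symmetry $u(t)\mapsto\overline{u(-t)}$ preserves the equations, $\mu$ and $\nu_M$. So we may append the last two quantities for the conjugate data, and work on $[-T,T]$.

Along a subsequence $M_n$, on a new probability space, these variables converge almost surely. Denote the first two by $(f_n,h_n)$ and their limit by $(f,h)$. Then $u_0=f+h$ has law $\nu$. By Proposition \ref{approx}, almost surely \eqref{wnls} has a solution $u\in z+Y_\infty+X_{2\alpha}$ on $[-T,T]$, and
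\begin{equation}\label{lawconv}
\Phi^t_{M_n}(f_n+h_n)\to u\qquad\text{in }\mathcal{C}([-T,T],\HH^{-2}).
\end{equation}
The solution is unique in this class by Proposition \ref{local}. Now apply Proposition \ref{approx} to the constant sequence $(f,h)$. It shows that $\Phi^t_Mu_0-u\to0$ in $\mathcal{C}([-T,T],\HH^{-1})$ along the full sequence. In particular $u$ depends only on $u_0$, and not on the decomposition or on $\alpha$.

The uniqueness class also depends only on $u_0$. Indeed
\[
U(t)u_0+\I F(U(\cdot)u_0)=z+Y_\infty+U(t)h+\LL_\infty(U(\cdot)h)+\NN_\infty(U(\cdot)h),
\]
and the last three terms are in $X_{2\alpha}$. These conclusions hold on a $\sigma$-compact set of pairs $(f,h)$ of full measure, hence on a Borel set of $u_0$ of full $\nu$ measure. Intersecting over sequences $\alpha\to0$ and $T\to\infty$ proves (2).

By \eqref{lawconv}, the law of the path $\Phi^tu_0$ under $\nu$ is, on each $[-T,T]$, a limit of the laws of stationary processes. So this process is stationary. Thus $\Phi^t$ preserves $\nu$, and $(\Phi^su_0,\Phi^{s+t}u_0)$ has the same law as $(u_0,\Phi^tu_0)$. The latter law is carried by the graph of $\Phi^t$. This proves (3). \qed

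\section{Radial data and general powers}\label{rad}

We prove Theorem \ref{main2}. We iterate directly with the dispersive estimate, an idea of Cazenave-Weissler \cite{CW}. That estimate was used for a priori bounds on random solutions in \cite{La}.

Let $q=p+1$ and $\gamma=d(\frac12-\frac1q)$. The hypothesis on $p$ says that $\gamma<1$. By Mehler's formula, $\|U(t)\|_{L^{q'}\to L^q}\lesssim|\sin2t|^{-\gamma}$. The proof of \eqref{k2} works in any dimension, so the $S_M$ are uniformly bounded on $L^q$ and $L^{q'}$ and converge strongly to the identity. Let $\mathcal{E}$ be the completion of the span of the radial eigenfunctions in the norm
\[
\|g\|_{\mathcal{E}}=\sup_t\|U(t)g\|_q .
\]
Then $U(t)$ is a strongly continuous group of isometries of $\mathcal{E}$.

We first check that $\mu_{\mathrm{rad}}(\mathcal{E})=1$. Here $\lambda_k^2=4k+d$. By \cite[Proposition 2.4]{IRT}, $\|e_k\|_q\lesssim\lambda_k^{-\delta}$ for some $\delta>0$ whenever $2<q<\frac{2d}{d-2}$. So for $r\geq q$,
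\[
\|U(t)P_Nf\|_{L^r(\Omega,L^q)}\lesssim\Big(\sum_{\lambda_k\sim N}\lambda_k^{-2}\|e_k\|_q^2\Big)^{1/2}\lesssim N^{-\delta}.
\]
A time derivative costs $N^2$, so the fundamental theorem of calculus over a period gives $\E\|P_Nf\|_{\mathcal{E}}^r\lesssim N^{2-r\delta}$. Taking $r$ large shows that $\mu_{\mathrm{rad}}$ is a Gaussian measure on $\mathcal{E}$. By Fernique's theorem, $\mu_{\mathrm{rad}}(\|f\|_{\mathcal{E}}>\lambda)\leq Ce^{-c\lambda^2}$.

For $\tau\leq1$ and radial $G\in\mathcal{C}([-\tau,\tau],L^{q'})$, the dispersive estimate gives
\[
\sup_{|t|\leq\tau}\|\I G(t)\|_{\mathcal{E}}\lesssim\tau^{1-\gamma}\|G\|_{L^\infty_tL^{q'}_x}.
\]
Approximating $G$ by $S_MG$ shows that $\I G\in\mathcal{C}([-\tau,\tau],\mathcal{E})$. The map $u\mapsto|u|^{p-1}u$ is Lipschitz from the ball of radius $\lambda$ in $L^q$ to $L^{q'}$, with constant $O(\lambda^{p-1})$. Hence for $\|u_0\|_{\mathcal{E}}\leq\lambda$ and $\lambda\geq1$, a contraction solves \eqref{nls} in $\mathcal{E}$ for $|t|\leq c\lambda^{-C}$, with bound $2\lambda$. The same estimate in $L^q$, which needs no symmetry, gives uniqueness in $\mathcal{C}_tL^q_x$.

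All this holds uniformly in $M$ for the flow $\Psi^t_M$ of $\ii\partial_tu=Hu+S_M(|S_Mu|^{p-1}S_Mu)$. Since $S_M\to1$ uniformly on compact sets, these local solutions converge to that of \eqref{nls} whenever their data converge in $\mathcal{E}$.

The flow $\Psi_M^t$ preserves $\mathrm{d}\pi_M=\exp(-\frac2q\|S_Mu\|_q^q)\dd\mu_{\mathrm{rad}}$. The densities are at most $1$ and converge pointwise on $\mathcal{E}$ to that of the Gibbs measure $\pi$, which is positive. Dividing $[-T,T]$ into local intervals, we get
\[
\pi_M\Big(\sup_{|t|\leq T}\|\Psi^t_Mu_0\|_{\mathcal{E}}>2\lambda\Big)\lesssim\lambda^Ce^{-c\lambda^2}.
\]
By Fatou's lemma, for almost every $u_0$ this supremum is bounded along a subsequence. Iterating the local convergence along it, we see that the solution $u$ of \eqref{nls} exists on $[-T,T]$. Iterating once more, $\Psi^t_Mu_0\to u(t)$ along the full sequence. For bounded continuous $\varphi$ on $\mathcal{E}$, we pass to the limit in $\int\varphi\circ\Psi^t_M\dd\pi_M=\int\varphi\dd\pi_M$. This proves invariance.

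Finally, let $d\geq3$ and $q\geq\frac{2d}{d-2}$. The variance $\E|f(x)|^2$ is the supremum of $|g(x)|^2/\|g\|^2_{\HH^1}$ over radial $g$. A bump function at scale $|x|\leq1$ shows that it is $\gtrsim|x|^{2-d}$. Hence $\E\|f\|_q^q=\infty$. The Gaussian zero-one law and Fernique's theorem then give $\|f\|_q=\infty$ almost surely. \qed

\end{document}
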